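\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}
\title{Real Grassmannians, holomorphic discs and paraconformal deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{LM2}, LeBrun and Mason used holomorphic discs in $\CP^3$ to describe the self--dual conformal structures of neutral signature on $S^2\times S^2$ which are close to the flat one. This four--manifold is the case $n=2$ of the Grassmannian of oriented two--planes in $\R^{n+2}$. For larger $n$ the counterpart of a self--dual conformal structure is a right--flat, or torsion--free, paraconformal structure.

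We solve the deformation problem for these structures for every $n\geq 2$, with no smallness assumption. Each structure in the connected component of the flat one is a moduli space of holomorphic discs in $\CP^{n+1}$ with boundary on a totally real copy of $\RP^{n+1}$. This submanifold is unique up to projective transformations and complex conjugation, and it can be perturbed arbitrarily, so the moduli space is infinite--dimensional.

For the Grassmannian of unoriented two--planes the answer is the opposite: the whole connected component consists of flat structures.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{P} Penrose showed that a half--flat holomorphic conformal structure is locally a space of rational curves in a complex three--fold. Real half--flat structures of signature $(2,2)$ obey an ultra--hyperbolic system and need not be analytic, so they are not all obtained in this way. LeBrun and Mason \cite{LM2}, building on their work on Zoll surfaces \cite{LM1}, found a global substitute in which the curves are replaced by discs. They proved that half--flat structures near the standard one on $S^2\times S^2$ correspond to embeddings of $\RP^3$ in $\CP^3$ near the standard embedding.

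The local theory extends to higher dimensions. A \emph{paraconformal}, or almost Grassmannian, structure of type $(n,k)$ is a local factorisation of the tangent bundle as a tensor product of bundles of ranks $n$ and $k$ \cite{BE, AG}. It is modelled on the Grassmannian of $k$--planes in $\R^{n+k}$. If $n,k\geq 3$, then a structure with a compatible torsion--free connection is locally flat \cite{Go, BE}. This leaves $k=2$. Here the torsion--free condition for $n\geq3$, and half--flatness for $n=2$, are both instances of \emph{right--flatness}, and there are many curved local examples. They are the solution spaces of the torsion--free systems of second order ODEs studied by Grossman \cite{Gr}. Mettler \cite{Me} constructed a complex structure on an open disc bundle over any oriented right--flat manifold, and used it to classify certain reductions of the flat model.

Our aim is to answer the corresponding global question. Let $\Gr^+$ and $\Gr$ be the Grassmannians of oriented and unoriented two--planes in $\R^{n+2}$, where $n\geq 2$, and set $m=n+1$. By a \emph{deformation} of either we shall mean a right--flat structure on it which lies in the connected component of the flat structure, for the $C^\infty$ topology. We shall find all the deformations. The closest earlier result is the theorem of \cite{LM2}, which treats small deformations with $n=2$. We are not aware of an earlier classification for $n\geq 3$, even for small deformations.

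The article is arranged as follows. In \S\ref{review} we describe right--flat structures by a Lax distribution, which defines a foliation of a circle bundle. In \S\ref{zoll} we study the \emph{Zollfrei} structures, for which all leaves are spheres. An intersection count shows that this property cannot be lost in a limit, so that every deformation of $\Gr^+$ has it. In \S\ref{twistor} we collapse the leaves to obtain a compact complex manifold, and identify it with $\CP^m$. In \S\ref{discs} we reverse the construction, starting from the following data.

\begin{defn}[Half--lines and rulings]\label{ruling}
Let $P$ be a compact totally real submanifold of real dimension $m$ in a complex $m$--fold $Z$. A half--line is an embedded closed holomorphic disc $D\subset Z$, smooth up to the boundary, such that $D\cap P=\p D$, and such that its normal bundle, with the real sub--bundle $TP/T\p D$ over the boundary, is isomorphic to $\OO(1)^{\oplus n}$ on a hemisphere of $\CP^1$, with its standard real sub--bundle over $\RP^1$.

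A ruling of $P$ is a compact connected component $M$ of the space of half--lines. We then call $(P,M)$ a ruled pair.
\end{defn}

The \emph{standard pair} in $\CP^m$ consists of $\RP^m$ and the hemispheres of the complexified real lines. Two ruled pairs are \emph{isotopic} if they are joined by a smooth one--parameter family of ruled pairs. Every ruling carries a natural right--flat structure, and we obtain:

\begin{thm}\label{main}
Let $n\geq 2$. Assigning to $(P,M)$ the right--flat structure of $M$ gives a bijection between
\begin{enumerate}
\item ruled pairs in $\CP^{n+1}$ isotopic to the standard pair, up to holomorphic and anti--holomorphic automorphisms of $\CP^{n+1}$;
\item deformations of $\Gr^+$, up to isomorphism.
\end{enumerate}
\end{thm}

The submanifold $P$ is not subject to any differential equation:

\begin{thm}\label{free}
The submanifolds $P$ which occur in Theorem \ref{main} form a $C^\infty$--open set of submanifolds of $\CP^{n+1}$ containing $\RP^{n+1}$. In particular the deformations of $\Gr^+$ depend on $n+1$ arbitrary functions of $n+1$ variables.
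\end{thm}

None of this freedom survives on the unoriented Grassmannian. In \S\ref{rigidity} we prove:

\begin{thm}\label{rigid}
Every deformation of $\Gr$ is isomorphic to the flat structure.
\end{thm}

The plan of collapsing the boundary of a disc bundle, and of recovering the geometry from the discs, is due to LeBrun and Mason \cite{LM1, LM2}. The passage to large deformations rests on Proposition \ref{closed}, and on Siu's theorem \cite{S} that $\CP^m$ cannot degenerate to another complex manifold.

\section{Paraconformal structures and Lax distributions}\label{review}

\subsection{Notation}
All real objects are smooth, and convergence means $C^\infty$ convergence. The spaces of structures which we consider are metrisable, so openness and closedness can be tested on sequences. The indices $i,j,k$ on frames run from $1$ to $n$, and $\nu$ labels the terms of a sequence. We write $O(t^\infty)$ for a smooth function which vanishes to infinite order at $t=0$. If $V$ is a real vector space or bundle, then $S(V)$ is its sphere of rays.

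\subsection{Paraconformal structures}
\begin{defn}[Right--flat paraconformal structure]
A paraconformal structure $\G$ on a $2n$--manifold $M$ is a circle bundle $\pi:F\to M$ of $n$--planes in $TM$, called $\alpha$--planes, which in suitable local frames $E_{i0},E_{i1}$ are the spans of
\[
V_i(\lambda)=E_{i0}+\lambda E_{i1},\quad i=1,\dots,n,\qquad \lambda\in\RP^1 .
\]
It is oriented if the fibres of $F$ are continuously oriented. It is right--flat if $F$ has a foliation $\D$ of rank $n$ such that $d\pi$ maps $\D_y$ onto the $\alpha$--plane $y$, for every $y\in F$.
\end{defn}

Distinct $\alpha$--planes at a point are transverse. A change of adapted frame changes $\lambda$ by a real M\"obius transformation depending on the point of $M$. Thus $F$ is the equator in a $\CP^1$--bundle over $M$, and an orientation selects a closed disc bundle
\[
\W\to M,\qquad \p\W=F,
\]
given by $\operatorname{Im}\lambda\geq 0$. If $M$ is simply connected, then every structure is orientable.

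\subsection{The Lax distribution}
\begin{lemma}\label{lax}
The foliation $\D$ is unique, and depends continuously on $\G$. It is locally spanned by
\begin{equation}\label{L}
L_i=E_{i0}+\lambda E_{i1}+f_i\frac{\p}{\p\lambda},
\end{equation}
where the $f_i$ are polynomials in $\lambda$.
\end{lemma}
\begin{proof}
By definition $\D$ is spanned by vector fields of the form (\ref{L}). Let $\theta^k=E^{k1}-\lambda E^{k0}$, where $E^{k0},E^{k1}$ is the dual coframe. These forms annihilate $\D$, so integrability gives
\[
0=\theta^k([L_i,L_j])=\theta^k([V_i,V_j])+f_i\delta^k_j-f_j\delta^k_i .
\]
Taking $k=j\neq i$ expresses $f_i$ as a cubic in $\lambda$, whose coefficients are determined by the frame and its first derivatives.
\end{proof}

We may therefore let $\lambda$ be complex, and define a complex distribution of rank $m$ on $\W$ by
\[
\T=\operatorname{span}\{L_1,\dots,L_n,\p_{\bar\lambda}\}.
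\]
It is independent of the frame and involutive, as both statements are identities between rational functions of $\lambda$ which hold for real $\lambda$. If $\operatorname{Im}\lambda>0$ then $\T\cap\overline{\T}=0$. Hence $\T$ is the bundle of $(0,1)$--vectors of a complex structure on $\W\setminus F$, as in \cite{LM2, Me}.

Let $N=TF/\D$, which has rank $m$. Along each leaf $S$ it carries the flat Bott connection, whose holonomy is the linear holonomy of the leaf. In the oriented case the vertical vector $\p_\lambda$ defines a section of $S(N)$. Transporting this section to a base point $y\in S$ gives a map
\begin{equation}\label{dev}
\widetilde S\longrightarrow S(N_y)\cong S^n
\end{equation}
from the universal cover, equivariant for the linear holonomy.

\begin{lemma}\label{develop}
The map (\ref{dev}) is a local diffeomorphism. If $S$ is compact with finite fundamental group, then it is a diffeomorphism.
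\end{lemma}
\begin{proof}
The covariant derivative of $\p_\lambda$ along $L_i$ is $[L_i,\p_\lambda]$, which equals $-E_{i1}$ modulo $\p_\lambda$. The classes of $E_{i1}$ and $\p_\lambda$ form a basis of $N$, which proves the first statement. If $\widetilde S$ is compact then (\ref{dev}) is a covering, and $S^n$ is simply connected.
\end{proof}

\subsection{The flat model}\label{model}
The tangent space to $\Gr^+$ at a plane $\Pi$ is $\operatorname{Hom}(\Pi,\R^{m+1}/\Pi)$. Each line $\ell\subset\Pi$ defines an $\alpha$--plane, consisting of the maps which kill $\ell$. The leaves of $\D$ are obtained by fixing $\ell$, so they are $n$--spheres, and the leaf space is $\RP^m$. In particular $\pi_1(F)=\mathbb{Z}_2$. The fibre of $\W$ over $\Pi$ is a hemisphere of $\mathbb{P}(\Pi\otimes\C)$. The resulting map $\W\to\CP^m$ collapses the leaves, and is a biholomorphism from $\W\setminus F$ to $\CP^m\setminus\RP^m$.

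\section{Zollfrei structures}\label{zoll}

In this section $M$ is compact and connected, and all structures are oriented and right--flat.

\begin{defn}[Zollfrei structure]
We call $\G$ Zollfrei if every leaf of $\D$ is compact and simply connected.
\end{defn}

The name is borrowed from four dimensions \cite{LM2}, where it refers to the null geodesics being closed. By Lemma \ref{develop} and Reeb's local stability theorem, the leaves of a Zollfrei structure are the fibres of an $S^n$--bundle
\[
q:F\to P
\]
over a compact $m$--manifold. We have $N=q^*TP$, and Lemma \ref{develop} says that
\begin{equation}\label{sphere}
F\longrightarrow S(TP),\qquad y\longmapsto [dq_y(\p_\lambda)]
\end{equation}
is a diffeomorphism.

\subsection{Intersections of leaves}
\begin{lemma}\label{count}
If $\G$ is Zollfrei, then $\pi_1(F)$ has finite order $d$. For any two leaves $S$ and $S'$, possibly equal, there are at most $d$ pairs $(y,y')\in S\times S'$ with $\pi(y)=\pi(y')$ and $y\neq y'$. If $d=2$, then $q$ embeds every fibre of $\pi$ in $P$.
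\end{lemma}
\begin{proof}
Let $S=q^{-1}(p)$. For $y\in S$, parametrise the oriented fibre of $\pi$ through $y$ by $c(y,t)$, $0\leq t\leq 1$, with $c(y,0)=c(y,1)=y$. Set
\[
e=q\circ c:S\times[0,1]\to P .
\]
For $0<t<1$ the $\alpha$--planes $y$ and $c(y,t)$ are transverse. Hence $c$ is transverse to $\D$, and $e$ is a local diffeomorphism.

Both ends of the cylinder are mapped to $p$. In coordinates centred at $p$ write $e(y,t)=t\,w(y,t)$ near $t=0$. By (\ref{sphere}) the map $y\mapsto[w(y,0)]$ is a diffeomorphism onto $S^n$. Therefore $(y,t)\mapsto([w],t|w|)$ is a diffeomorphism between collars of $S\times\{0\}$ and $S^n\times\{0\}$. The same holds at $t=1$. Collapsing each end to a point, we obtain a local homeomorphism $S^m\to P$.

This map is the universal covering of $P$. Its degree is $d=|\pi_1(P)|=|\pi_1(F)|$, as the fibres of $q$ are simply connected. The pairs in the statement give distinct preimages of the point $q(S')$, so there are at most $d$ of them. If $d=2$, then the two poles are the only preimages of $p$, which proves the last statement.
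\end{proof}

\subsection{Stability and limits}
Suppose that $\G_\nu\to\G$. For large $\nu$ the bundles $F_\nu$ can be identified with $F$ by fibrewise projective maps converging to the identity, and these also identify $\W_\nu$ with $\W$. By Lemma \ref{lax} we then have $\D_\nu\to\D$ and $\T_\nu\to\T$.

The next statement is a case of the stability of fibrations \cite{LR}, which is applied in the same way in \cite{LM2}.

\begin{prop}\label{open}
If $\G_\nu\to\G$ and $\G$ is Zollfrei, then $\G_\nu$ is Zollfrei for large $\nu$. Its leaves are the fibres of maps $q_\nu:F\to P$ with $q_\nu\to q$.
\end{prop}
\begin{proof}
Over a ball $U\subset P$ write $F=S^n\times U$, and regard $\D_\nu$ as a flat connection on $S^n\times U\to S^n$ close to the trivial one. Parallel transport along the meridians from the north pole is defined on a smaller ball. By flatness, and since the set of meridians is connected, its value at the south pole is independent of the meridian. Thus the leaves are graphs of maps $S^n\to U$. These converge to constants, smoothly in the initial point. Finitely many such balls account for all the leaves.

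Embed $P$ in a Euclidean space, and let $r$ be a retraction of a tubular neighbourhood onto $P$. Define $q_\nu(y)$ by applying $r$ to the mean value of $q$ over the $\D_\nu$--leaf of $y$, taken with respect to a fixed metric on $F$. Then $q_\nu$ is constant on leaves and converges to $q$. For large $\nu$ it is homotopic to $q$ through submersions. Its fibres are therefore connected, and so they are the leaves.
\end{proof}

A limit of fibrations can in general have non--compact leaves. Lemma \ref{count} prevents this here.

\begin{prop}\label{closed}
If $\G_\nu\to\G$ and every $\G_\nu$ is Zollfrei, then $\G$ is Zollfrei.
\end{prop}
\begin{proof}
Fix a metric on $F$. The number $d=|\pi_1(F)|$ is finite and independent of $\nu$.

We first bound the intrinsic diameters of the leaves of $\D_\nu$. Given $y\in F$, choose $y'\neq y$ in the same fibre of $\pi$. Small pieces of the $\D$--leaves through $y$ and $y'$ project to $n$--dimensional submanifolds of $M$ which meet transversally. Transverse intersections persist under perturbation. Hence there are $\epsilon>0$ and a neighbourhood $B$ of $y$ with the following property: for large $\nu$ and any $y_1\in B$, the $\epsilon$--balls about $y_1$ and $y'$ in their $\D_\nu$--leaves are disjoint, and their projections to $M$ intersect.

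Let $S$ be any leaf of $\D_\nu$, and $S'$ the leaf of $\D_\nu$ through $y'$. Every point of $S\cap B$ is then within intrinsic distance $\epsilon$ of the first member of one of the pairs counted in Lemma \ref{count}. Thus $S\cap B$ is covered by $d$ intrinsic balls of radius $\epsilon$. Finitely many sets $B$ cover $F$, and $S$ is connected. It follows that all leaves of all $\D_\nu$, for large $\nu$, have diameter at most some constant $R$.

Now let $S$ and $S_\nu$ be the leaves of $\D$ and $\D_\nu$ through a given point $y$. Pass to a subsequence for which $S_\nu$ has a Hausdorff limit $\Sigma$. Paths from $y$ of length at most $R$ tangent to $\D_\nu$ subconverge to paths of length at most $R$ tangent to $\D$. Therefore $\Sigma$ lies in the closed intrinsic $R$--ball of $S$. Conversely any path in $S$ starting at $y$ is a limit of paths in $S_\nu$, so $S\subset\Sigma$. Hence $S=\Sigma$ is a compact leaf. For large $\nu$ the sphere $S_\nu$ lies in a tubular neighbourhood of $S$ and is transverse to its fibres. It therefore covers $S$, and $\pi_1(S)$ is finite.

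Suppose that a loop $\gamma$ is non--trivial in $\pi_1(S)$. By Lemma \ref{develop} its linear holonomy acts on $S(N_y)\cong\widetilde S$ as a non--trivial deck transformation, so it does not have the eigenvalue $1$. The return maps of $\D_\nu$ along $\gamma$ converge to that of $\D$. By the implicit function theorem they have, for large $\nu$, a fixed point at which the derivative is not the identity. This is impossible, as the leaves of $\D_\nu$ are simply connected. Thus $\pi_1(S)$ is trivial.
\end{proof}

Propositions \ref{open} and \ref{closed} show that every deformation of $\Gr^+$ is Zollfrei, with $d=2$.

\section{The twistor space}\label{twistor}

\subsection{Collapsing the leaves}
Let $\G$ be Zollfrei. Its \emph{twistor space} $Z$ is the quotient of $\W$ in which every leaf in $F=\p\W$ is collapsed to a point. Write $\beta:\W\to Z$ for the quotient map, so that $\beta(F)=P$. We shall compare $(\W,\T)$ near its boundary with the real blow--up of $\C^m$ along $\R^m$, whose involutive structure was studied by Eastwood and Graham \cite{EG}. The two agree to infinite order, so the smooth Newlander--Nirenberg theorem is sufficient.

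\begin{prop}\label{blowdown}
The space $Z$ has a unique structure of a compact complex $m$--fold for which $\beta$ is biholomorphic on $\W\setminus F$. The map $\beta$ is smooth, and $P$ is a totally real submanifold.
\end{prop}
\begin{proof}
Realise $P$ as a real--analytic submanifold of some $\R^l$. It has a complexification $P_\C\subset\C^l$, and the nearest point projection extends to a holomorphic retraction $r$ onto $P_\C$, defined near $P$. Write $\lambda=\sigma+it$. By Borel's lemma and a partition of unity, $q$ extends to a map $\tilde q:\W\to\C^l$ with Taylor series
\begin{equation}\label{borel}
\sum_{s=0}^\infty\frac{(it)^s}{s!}\,\frac{\p^sq}{\p\sigma^s}
\end{equation}
along $F$. This is the unique series extending $q$ for which $\p_{\bar\lambda}\tilde q=O(t^\infty)$, so it does not depend on the frame. Set $\Phi=r\circ\tilde q$ near $F$.

Let $z=u+iv$ be holomorphic coordinates on $P_\C$ which are real on $P$, and pull them back by $\Phi$. Then $\p_{\bar\lambda}z=O(t^\infty)$. The coefficients of $L_i$ are holomorphic in $\lambda$, so $\p_{\bar\lambda}(L_iz)=O(t^\infty)$ as well. Moreover $L_iz=0$ at $t=0$, as $q$ is constant on the leaves. The uniqueness of the series (\ref{borel}) now gives
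\begin{equation}\label{flat}
L_iz=O(t^\infty),\qquad \p_{\bar\lambda}z=O(t^\infty).
\end{equation}

We have $v=tw$, where $w=\p_\sigma u$ at $t=0$. By (\ref{sphere}) the map $(u,[w],t|w|)$ is a diffeomorphism near $t=0$. In other words $\Phi$ lifts to a diffeomorphism $\widehat\Phi$ from a collar of $F$ to a collar of the boundary in the oriented real blow--up of $P_\C$ along $P$. Thus $\Phi$ identifies a neighbourhood of $P$ in $Z$ with a neighbourhood of $P$ in $P_\C$. This makes $Z$ a smooth manifold, and $\beta$ a smooth map.

Let $A$ and $B$ be the $m\times m$ matrices obtained by applying the frame $L_i,\p_{\bar\lambda}$ of $\T$ to the components of $z$ and of $\bar z$ respectively. Together with its conjugate this frame has determinant a non--zero multiple of $t^n$, relative to $E_{i0},E_{i1},\p_\sigma,\p_t$. The Jacobian of $\Phi$ is that of polar coordinates on $\R^m$, so it is $t^n$ times a non--vanishing function. Therefore
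\[
\det\begin{pmatrix}A&B\\ \bar B&\bar A\end{pmatrix}=t^{2n}\cdot(\text{a non--vanishing function}).
\]
By (\ref{flat}) $A=O(t^\infty)$, so $|\det B|\geq ct^n$ for some $c>0$, and $\mu=B^{-1}A=O(t^\infty)$.

Off $P$ the distribution $\Phi_*\T$ is spanned by the components of $\p_{\bar z}+\mu\,\p_z$. Each derivative with respect to $(u,v)$ costs at most one power of $t$, so $\mu$ extends smoothly by zero across $P$. We obtain a smooth almost complex structure $J$ on $Z$, for which $P$ is totally real. It is integrable on a dense set, and hence everywhere.

A continuous function which is holomorphic away from a submanifold of positive codimension is holomorphic. This gives the uniqueness.
\end{proof}

By the same removability statement, an orientation preserving isomorphism of Zollfrei structures induces a biholomorphism of their twistor spaces which respects the submanifolds $P$. An orientation reversing isomorphism, composed with $\lambda\mapsto\bar\lambda$, induces an anti--holomorphic one.

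\begin{lemma}\label{continuity}
If $\G_\nu\to\G$ are Zollfrei, then for large $\nu$ the pairs $(Z_\nu,P_\nu)$ can be identified with $(Z,P)$ by diffeomorphisms in such a way that $J_\nu\to J$ and $\beta_\nu\to\beta$.
\end{lemma}
\begin{proof}
Use the maps $q_\nu$ of Proposition \ref{open}. Each coefficient in (\ref{borel}) is bounded in every $C^s$ norm, uniformly in $\nu$. We can therefore use the same cut--off functions in Borel's lemma for all $\nu$, and then $\widehat\Phi_\nu\to\widehat\Phi$. The maps $\widehat\Phi_\nu^{-1}\circ\widehat\Phi$ converge to the identity on a fixed collar. After shrinking the collar they extend to diffeomorphisms of $\W$ converging to the identity. These descend to diffeomorphisms $Z\to Z_\nu$ which are the identity of $P_\C$ near $P$.

The convergence of $\beta_\nu$ is clear, as is that of $J_\nu$ away from $P$. Near $P$ we have $A_\nu\to A$ and $B_\nu\to B$, where all $A_\nu$ are $O(t^\infty)$, and $|\det B_\nu|\geq ct^n$ with $c$ independent of $\nu$. Hence every derivative of $\mu_\nu$ with respect to $(u,v)$ is bounded uniformly in $\nu$, and $\mu_\nu\to\mu$.
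\end{proof}

\subsection{Identification with projective space}
We shall use three results from complex geometry.
\begin{enumerate}
\item[(a)] (Kuranishi \cite{Ku}.) A compact complex manifold $(Z,J)$ is the central fibre of a holomorphic family over a germ of an analytic subset $\mathcal B\subset H^1(Z,TZ)$ with the following property. If complex structures $J_\nu$ converge to $J$, then for large $\nu$ they are isomorphic to the fibres over points $b_\nu\to0$, by diffeomorphisms which tend to the identity in any prescribed $C^s$ norm.
\item[(b)] (Kobayashi--Ochiai \cite{KO}.) A Fano $m$--fold whose first Chern class is divisible by $m+1$ is $\CP^m$.
\item[(c)] (Siu \cite{S}.) If all fibres of a holomorphic family of compact complex manifolds over a disc, other than the central one, are biholomorphic to $\CP^m$, then so is the central fibre. No K\"ahler assumption is made.
\end{enumerate}

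\begin{prop}\label{cpm}
The twistor space of every deformation of $\Gr^+$ is biholomorphic to $\CP^m$.
\end{prop}
\begin{proof}
The statement does not depend on the orientation, and it holds for the flat model by \S\ref{model}. It defines an open set of deformations by Lemma \ref{continuity} and (a), as $H^1(\CP^m,T\CP^m)=0$. We must show that this set is closed.

By Lemma \ref{continuity} we may suppose that $J_\nu\to J$ and $(Z,J_\nu)\cong\CP^m$. Choose an irreducible component of $\mathcal B$ through $0$ containing infinitely many of the $b_\nu$, and pull the Kuranishi family back to a resolution of it. This gives a family $f:\mathcal X\to Y$ over a connected complex manifold, with one fibre $(Z,J)$ and another fibre $\CP^m$.

Let $\mathcal K$ be the relative canonical bundle. The sheaf $f_*\mathcal K^{-1}$ is coherent. The length two subschemes of the fibres form a space which is proper over $Y$, and those onto which the local sections of $f_*\mathcal K^{-1}$ fail to restrict surjectively form an analytic subset. By Remmert's theorem its image $Y_0\subset Y$ is analytic. A point whose fibre is $\CP^m$ does not lie in $Y_0$: there $\mathcal K^{-1}$ is very ample and has no higher cohomology, so its sections extend to the nearby fibres. Thus $Y_0\neq Y$.

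Every fibre over $Y\setminus Y_0$ is Fano, and its first Chern class is divisible by $m+1$ for topological reasons. By (b) it is $\CP^m$. If $(Z,J)$ lies over a point of $Y_0$, choose a disc in $Y$ centred at this point and meeting $Y_0$ nowhere else, and apply (c).
\end{proof}

\section{Holomorphic discs}\label{discs}

\subsection{Paraconformal structures from rulings}
Let $P\subset Z$ be as in Definition \ref{ruling}. The normal Riemann--Hilbert problem of a half--line $D$ has all its partial indices equal to $1$, so it is unobstructed. We shall use the standard consequence of the implicit function theorem \cite{Gl, L}. The half--lines near $D$ form a smooth manifold, whose tangent space at $D$ consists of the holomorphic normal fields with boundary values in $TP/T\p D$. This family persists under small perturbations of $P$, depends smoothly on the perturbation, and contains all nearby holomorphic discs with boundary on the perturbed submanifold. In particular a ruling of $P$ extends uniquely to a nearby ruling of every submanifold sufficiently close to $P$.

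\begin{lemma}\label{fromdiscs}
A ruling $M$ has a natural oriented right--flat structure, for which $\W$ is the universal disc. The evaluation map $\mathrm{ev}:\W\to Z$ is constant on the leaves of $\D$, and holomorphic on $\W\setminus F$.
\end{lemma}
\begin{proof}
The tangent space $T_DM$ is the space of real sections of $\OO(1)^{\oplus n}$, that is $\R^n\otimes\R^2$. Define the $\alpha$--planes to be the spaces of sections which vanish at a given point of $\p D$. This identifies $\p D$ projectively with the fibre of $F$. It therefore orients the fibre, and identifies $D$ with the fibre of $\W$.

The normal fields span $TP/T\p D$ at each boundary point, so $\mathrm{ev}:F\to P$ is a submersion. Its fibres are $n$--dimensional, and their tangent spaces project onto the corresponding $\alpha$--planes. Hence the structure is right--flat, and $\D$ is the kernel of $d\,\mathrm{ev}|_F$.

On each disc the $(1,0)$--part of $d\,\mathrm{ev}(L_i)$ is holomorphic in $\lambda$. It vanishes for real $\lambda$, and so it vanishes identically. Thus $d\,\mathrm{ev}$ maps $\T$ to $T^{0,1}Z$.
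\end{proof}

\subsection{Rulings from paraconformal structures}
\begin{lemma}\label{todiscs}
Let $\G$ be a Zollfrei structure on $M$ with $d=2$. The discs $D_x=\beta(\W_x)$, $x\in M$, form a ruling of $P\subset Z$, and $x\mapsto D_x$ is an isomorphism from $\G$ to the structure of Lemma \ref{fromdiscs}.
\end{lemma}
\begin{proof}
The interiors of the $D_x$ are embedded, pairwise disjoint and disjoint from $P$. The boundaries are embedded by Lemma \ref{count}.

Varying $x$ gives a complex linear map from $T_xM\otimes\C$ to the holomorphic normal fields along $D_x$. As $d\beta(\T)\subset T^{0,1}Z$, the field corresponding to $V_i(\lambda)$ vanishes at the point $\lambda$. We obtain a holomorphic map to the normal bundle from the bundle with fibres
\[
(T_xM\otimes\C)/\operatorname{span}\{V_i(\lambda)\},
\]
which is $\OO(1)^{\oplus n}$. This map is an isomorphism in the interior, where $\beta$ is a diffeomorphism. At a boundary point $y$ it is the complexification of the isomorphism $T_xM/y\to TP/T\p D_x$ induced by $dq$.

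Hence $D_x$ is a half--line, and $T_xM$ is identified with the real sections of its normal bundle, compatibly with the $\alpha$--planes. The map $x\mapsto D_x$ is an injective local diffeomorphism from a compact connected manifold, so its image is a ruling.
\end{proof}

\subsection{The correspondence}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\G$ be a deformation of $\Gr^+$. By \S\ref{zoll}, Proposition \ref{cpm} and Lemma \ref{todiscs} it is the structure of a ruled pair in $\CP^m$, which we call its twistor pair. By the remark after Proposition \ref{blowdown}, the isomorphism class of $\G$ determines this pair up to holomorphic and anti--holomorphic automorphisms.

We claim that the twistor pair is isotopic to the standard pair. This property is unaffected by the automorphisms, as $PGL(m+1,\C)$ is connected and complex conjugation preserves the standard pair. Suppose that $\G_\nu\to\G$, and identify $(Z,J)$ with $\CP^m$. By Lemma \ref{continuity} and (a) there are biholomorphisms $(Z,J_\nu)\to\CP^m$ which tend to the identity, and the convergence is smooth by elliptic regularity. The twistor pairs of $\G_\nu$ therefore converge to that of $\G$. By the unique persistence of rulings they are isotopic to it for large $\nu$. Thus the set of deformations with the claimed property is open and closed, and it contains the flat model.

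Conversely let $(P_s,M_s)$, $0\leq s\leq 1$, be an isotopy starting at the standard pair. The manifolds $M_s$ can be smoothly identified with $\Gr^+$, and Lemma \ref{fromdiscs} gives a path $\G_s$ of right--flat structures. These are deformations of $\Gr^+$. It remains to show that the twistor pair of $\G_s$ is $(P_s,M_s)$.

By Lemma \ref{fromdiscs} we can write $\mathrm{ev}_s=h_s\circ\beta_s$, where $h_s:Z_s\to\CP^m$ is continuous, and holomorphic away from the leaf space. Hence $h_s$ is holomorphic. The map $\mathrm{ev}_s$ sends $\p\W$ to $P_s$, which has real codimension $m\geq3$. It therefore has a well defined degree over the connected set $\CP^m\setminus P_s$. This degree is independent of $s$, and equals $1$ at $s=0$. By Proposition \ref{cpm}, $h_s$ is a holomorphic self--map of $\CP^m$ of topological degree one, and so it is a biholomorphism. It carries the discs $\beta_s(\W_x)$ to the members of $M_s$. It carries the leaf space onto $P_s$, as $\mathrm{ev}_s:F\to P_s$ is a submersion from a compact manifold to a connected one. The two constructions are thus inverse to each other.
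\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $(P,M)$ be isotopic to the standard pair. A submanifold $P'$ close to $P$ is the image under the exponential map of a small normal vector field. Scaling this field joins $P'$ to $P$ through submanifolds close to $P$, and the ruling persists along the path. Hence $P'$ also occurs.

The normal bundle of a totally real $P$ is isomorphic to $TP$. Every sufficiently small vector field on $\RP^{n+1}$ therefore gives a deformation of $\Gr^+$. By Theorem \ref{main}, two of these can be isomorphic only if the corresponding submanifolds lie in one orbit of the finite--dimensional group generated by $PGL(n+2,\C)$ and complex conjugation.
\end{proof}

\subsection{The flat case}
\begin{lemma}\label{standard}
The only ruling of $\RP^m\subset\CP^m$ is the standard one.
\end{lemma}
\begin{proof}
By Schwarz reflection a half--line extends to a holomorphic map $\CP^1\to\CP^m$ which commutes with conjugation. The pull--back of $T\CP^m$ is an extension of $\OO(1)^{\oplus n}$ by $\OO(2)$, and has degree $m+1$. Hence the map has degree one, and the half--line is a hemisphere of a real line.
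\end{proof}

\begin{rem}
A locally flat structure on the compact simply connected manifold $\Gr^+$ is isomorphic to the model by its developing map. A deformation is therefore locally flat if and only if $P$ is projectively equivalent to $\RP^m$. For example, let $P\neq\RP^m$ be a small perturbation which agrees with $\RP^m$ outside a small ball in $\CP^m$. Two projective copies of $\RP^m$ which share an open set coincide, so this deformation is curved. On the other hand the hemispheres which miss the ball still belong to the ruling, so it is flat on an open set. In particular it is not real--analytic.
\end{rem}

\section{Rigidity of the unoriented Grassmannian}\label{rigidity}

\begin{proof}[Proof of Theorem \ref{rigid}]
A deformation of $\Gr$ lifts to a deformation $\G$ of $\Gr^+$ which is invariant under the deck transformation $\tau$. In the flat model $\tau$ reverses the orientation of the fibres of $F$, and by continuity it does so for $\G$. By Proposition \ref{cpm} it induces an anti--holomorphic involution $\rho$ of $Z=\CP^m$ which preserves $P$.

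We claim that $\rho|_P$ is the identity. This is so in the flat model. By Proposition \ref{open} the involution $\rho|_P$ depends continuously on the structure, so the condition is closed. It is also open, since by Newman's theorem \cite{N} an involution of a compact connected manifold which is sufficiently $C^0$--close to the identity is the identity. This proves the claim.

An anti--holomorphic involution of $\CP^m$ which has a fixed point is projectively conjugate to the standard conjugation. We may therefore assume that $P\subset\RP^m$, and then $P=\RP^m$ as both are closed connected $m$--manifolds. By Lemmas \ref{todiscs} and \ref{standard}, $\G$ is isomorphic to the flat structure on the space of hemispheres. Under this isomorphism $\tau$ acts by conjugation, so it exchanges the two hemispheres of each real line. The quotient is the flat structure on $\Gr$.
\end{proof}

\section{Outlook}

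We have described the connected component of the flat model in the space of right--flat structures on both Grassmannians of two--planes. We have not shown that there are no other components. Proposition \ref{blowdown} attaches a compact complex manifold to every Zollfrei structure, but our identification of it with $\CP^m$ uses the connection to the flat model. Whether the twistor space of an arbitrary Zollfrei structure is a projective space is not decided here.

The set of submanifolds in Theorem \ref{free} is open, and we have not located its boundary. Along an isotopy of totally real submanifolds a ruling could be lost through a jump in the normal bundle of a disc, or through a failure of compactness. An effective criterion on $P$ which rules out both would make Theorem \ref{main} more explicit.

\end{document}
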